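\documentclass[12pt]{amsart}
\usepackage{amssymb,geometry}

\newcommand{\VV}{\mathcal V}
\newcommand{\NN}{\mathcal N}
\newcommand{\CC}{\mathcal C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\pat}{pat}
\DeclareMathOperator{\val}{val}
\newcommand{\pf}{\noindent {\bf Proof: }}
\newcommand{\gap}{\vspace{5pt}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{mainthm}{Theorem}

\title[Quasisymmetric equivalence of polynomial Julia sets]{Quasisymmetric equivalence of hyperbolic polynomial Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when the connected Julia sets of two hyperbolic polynomials are quasisymmetrically equivalent. For quadratic polynomials it is enough that they be homeomorphic. In degree three, a single homeomorphism class contains infinitely many quasisymmetry classes. In general, the only obstruction is a mismatch of scales on two sides of a preperiodic cut point.
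\end{abstract}

\gap

A homeomorphism $h$ between metric spaces is {\em quasisymmetric} if, for some homeomorphism $\eta$ of $[0,\infty)$, the inequality $|x-a|\le t|x-b|$ implies $|h(x)-h(a)|\le\eta(t)|h(x)-h(b)|$. The Julia set of a hyperbolic rational map is self-similar up to bounded distortion, and one may hope that its topology dictates its quasisymmetry class. Ha\"{\i}ssinsky and Pilgrim \cite{HP} raised this question. They answered it in the negative by exhibiting Cantor sets of circles with different conformal dimensions.

As they pointed out, their method says nothing about polynomials: the Julia set of a hyperbolic polynomial, if connected, has conformal dimension $1$ \cite{Ca}. Luo, Mj and Mukherjee \cite{LMM} recently proved that all hyperbolic Julia sets shaped like the basilica are quasiconformally equivalent. They conjectured that two homeomorphic hyperbolic Julia sets of conformal dimension $1$ are always quasisymmetrically equivalent \cite[\S 1.4]{LMM}. Here we settle the question for polynomials with connected Julia sets.

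For quadratic polynomials, and more generally unicritical ones, topology does determine geometry.

\begin{mainthm}\label{thm:uni}
If the Julia sets of two hyperbolic polynomials $z^d+c$ and $z^e+c'$ are homeomorphic, then they are quasisymmetrically equivalent.
\end{mainthm}

With two critical points this fails.

\begin{mainthm}\label{thm:cubic}
There is an infinite sequence of hyperbolic cubic polynomials whose Julia sets are connected and homeomorphic to one another, but no two of which are quasisymmetrically equivalent.
\end{mainthm}

So the conjecture is false as stated. These examples also have a fixed degree, as was sought in \cite{HP}.

\gap

Both theorems are explained by one criterion. A {\em branch} of a connected Julia set $J$ at a point $p$ is the closure of a component of $J\setminus\{p\}$. A homeomorphism $h$ has {\em exponent} $\rho$ along such a branch if
\[ \frac{\log|h(x)-h(p)|}{\log|x-p|}\longrightarrow\rho \]
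as $x$ tends to $p$ in the branch. We call $h$ {\em balanced} at $p$ unless it has different exponents along two branches at $p$. A branch along which $h$ has no exponent imposes no condition. Our main result is

\begin{mainthm}\label{thm:main}
Let $f$ and $g$ be hyperbolic polynomials, of any degrees, with connected Julia sets. Then $J_f$ and $J_g$ are quasisymmetrically equivalent if and only if there is a homeomorphism $h:J_f\to J_g$ which is balanced at every point.

Moreover, $f$ has finitely many cycles, depending only on $f$, such that it suffices for $h$ to be balanced at their iterated preimages.
\end{mainthm}

No regularity is assumed of $h$, and it is usually not quasisymmetric itself. We use it only to extract a finite set of subdivision rules, from which a new homeomorphism is built. The exponents that matter are found by counting. On some sides of some periodic cut points, the Julia set has a distinguished sequence of points converging to the cut point. A homeomorphism must respect such sequences, while a quasisymmetry must also respect the relative speeds at which they converge. Everything else turns out to be flexible.

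\gap

Quasisymmetries of polynomial Julia sets have been constructed by matching subdivisions by Lyubich and Merenkov \cite{LM} and by Belk and Forrest \cite{BF}. Bonk and Meyer \cite{BM} used this method to uniformize uniformly branching trivalent trees. Our Proposition \ref{prop:rules} is a criterion of the same kind as those in \cite{BF,BM}. In these works and in \cite{LMM} one topological model is studied at a time, or the two subdivisions are given in advance. The difficulty here is to produce matching subdivisions from an arbitrary homeomorphism.

The obstruction in Theorem \ref{thm:cubic} is a counterpart of the stretch factors of Cashen and Martin \cite{CM}, which distinguish hyperbolic groups with homeomorphic boundaries. For Kleinian limit sets, see Ha\"{\i}ssinsky and Luo \cite{HL}. We also borrow from the theory of infinite words. The analysis in \S\,3 is a metric version of the description of regular words by sequences and shuffles \cite{Hb,BE}. In \S\,4 we use a theorem of Thomas \cite{Th}, with a selection argument modelled on Rabin's basis theorem \cite{Ra}; compare \cite{Co}.

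We do not treat rational maps, nor disconnected Julia sets other than Cantor sets, and we do not claim that our quasisymmetries extend to the plane.

The framework is set up in \S\S\,1 and 2, and the rules are constructed in \S\S\,3 and 4. The theorems are proved in \S\S\,5 and 6.

\section{Pieces of a Julia set}

A hyperbolic polynomial with connected Julia set is quasiconformally conjugate, near its Julia set, to a critically finite one \cite{Mc}. At a preperiodic point such a conjugacy has the same exponent along all branches, and we shall use the balance condition only at preperiodic points. So we assume that $f$ and $g$ are critically finite. We leave aside the maps $z^d$, which are the only ones whose Julia set is a Jordan curve.

We use the following standard properties of $J=J_f$; see \cite{DH}. It is locally connected. The boundaries of the bounded Fatou components, which we call {\em circles}, are the only simple closed curves in $J$. Two circles meet in at most one point, and every arc in $J$ contains an arc of a circle. There are finitely many branches at each point. Finally, by the Koebe theorem $J$ has {\em bounded turning}: any $x,y\in J$ lie in a subcontinuum of diameter at most $C|x-y|$.

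A {\em node} is a common endpoint of three otherwise disjoint arcs in $J$. Nodes are cut points and are dense in every arc. When only its germ matters, a branch at $p$ is called a {\em direction} at $p$.

\gap

Let $p\ne q$ be points which are cut points or lie on circles. If they are not on a common circle, exactly one component of $J\setminus\{p,q\}$ accumulates at both, and its closure is the {\em segment} from $p$ to $q$. If they are on a common circle, there are two such components. Their closures are {\em circular segments}, and their union is a {\em bead}. We count all three kinds of sets as segments, with {\em terminals} $p,q$. A {\em piece} is a segment, or a branch at a cut point; the only terminal of a branch is its {\em root}. A piece meets the closure of its complement only in its terminals.

The {\em spine} of a segment $A$ consists of its terminals and of the points which separate them in $A$. The {\em open spine} omits the terminals. The spine is compact, and it is linearly ordered once $A$ is oriented. Two points $x<y$ of it bound a {\em subsegment} $A[x,y]$, which is a bead exactly when $x$ and $y$ are consecutive. The spine of a circular segment is an arc. The {\em hanging branches} of $A$ are the branches which contain no terminal of $A$ and are rooted on its spine or on the circle of one of its beads. To {\em cut} $A$ at some points of its open spine is to decompose it into the subsegments between these points and the branches hanging at them.

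\begin{lemma}\label{lem:cells}
There is a finite forward invariant set $V$ of nodes with the following properties. Put $V_n=f^{-n}(V)$, and call the closure of a component of $J\setminus V_n$ a \emph{cell of level $n$}.
\begin{enumerate}
\item Each cell of level $n$ is a piece, which $f^n$ maps homeomorphically and with uniformly bounded distortion onto a cell of level $0$. The diameters of the cells tend to $0$.
\item The set of nodes is $\bigcup_n V_n$.
\item Two consecutive points of $V_n$ on a spine bound a cell of level $n$ or a bead.
\end{enumerate}
The same holds when $V$ is replaced by any $V_m$.
\end{lemma}

\pf Consider the Fatou components whose centers are critical points, postcritical points or branch points of the Hubbard tree. Let $V$ consist of the points where the tree meets their boundaries, and of the branch points of the tree which lie in $J$. By adding iterated preimages on these boundaries, we arrange that each of them contains at least two points of $V$.

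A component of $J\setminus V$ then runs along an edge of the tree, or along an arc of one of these circles, or is a branch missing the tree. So it has at most two boundary points, and its closure has a simply connected neighborhood free of postcritical points. Now (1) follows from the Koebe theorem and hyperbolicity. A node cannot be interior to arbitrarily small sets with two boundary points, which gives (2). If (3) failed, the subsegment would contain a further point of $V_n$, on a bead or in a hanging branch, and some cell would have three terminals. \qed

\gap

Two pieces are {\em similar} if they are equal, or if iterates of $f$ map them homeomorphically onto the same piece contained in a cell. The resulting map between them is a {\em similarity}. For oriented segments we ask that it preserve the orientation. Similarities have uniformly bounded distortion, and they are closed under composition, inversion and restriction to smaller pieces.

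\begin{lemma}\label{lem:generic}
There is a finite forward invariant set $E$, contained in the spines of the cells of level $0$, with the following property. Call a point \emph{marked} if its orbit meets $V\cup E$, and let $x$ be an unmarked point in the open spine of an oriented segment $A$. Then $x$ lies in the open spine of a subsegment $N$, similar to a cell of level $0$, such that every subsegment with terminal $x$ contains a subsegment similar to $N$.
\end{lemma}

\pf Form a finite directed graph whose vertices are the oriented cells of level $0$ with two terminals. There is an arrow from $e$ to $e'$ for each cell of level $1$ which is a subsegment of $e$ and is mapped by $f$ onto $e'$.

Let $x$ be a point of the open spine of $A$ which is not a node. For large $n$, the cell $e_n$ of level $n$ containing $x$ is a subsegment of $A$. The cells $f^n(e_n)$ follow a path in the graph, which eventually stays in one strongly connected component. Each cell of this component contains subsegments similar to all the others.

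Suppose that for infinitely many $n$ there is a subsegment of $e_n$, to the right of $e_{n+1}$, which is a cell of level $n+1$ mapping to a cell of this component. Then the conclusion holds on the right of $x$, with $N=e_n$ for $n$ large. Otherwise the path eventually always takes the rightmost arrow within the component. Then $f^n(x)$ is determined by $f^n(e_n)$, so it belongs to a finite set depending only on $f$. The same argument applies on the left. We let $E$ be the union of these finite sets. \qed

\gap

Marked points are preperiodic, and they form finitely many grand orbits. If $p$ falls on a cycle of period $n$ and multiplier $\mu$, put $\chi(p)=\frac1n\log|\mu|$. Suppose that $p$ is a marked point of the spine of $A$, with no immediate successor. The germ of $A$ to the right of $p$ is eventually periodic. So for every multiple $m$ of its period, and $y$ close to $p$, there is a similarity from $A[p,y]$ onto a smaller subsegment $A[p,y_1]$, whose derivative at $p$ has modulus $e^{-m\chi(p)}$. We call it a {\em return map} of order $m$. The same holds on the left.

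\section{Subdivision rules}

In this section we suppose given a number $\rho(p,p')>0$ for all marked points $p\in J_f$ and $p'\in J_g$, which depends only on their grand orbits.

A {\em pair} $(A,A')$ consists of pieces $A\subset J_f$ and $A'\subset J_g$ with marked terminals, and of a bijection $p\mapsto p'$ between their terminals. We also regard $(J_f,J_g)$ as a pair, without terminals. Two pairs are similar if their entries are, compatibly with the bijections.

A {\em rule} for $(A,A')$ is a finite collection of at least two pairs $(A_i,A_i')$, its {\em children}. We ask that the $A_i$ have union $A$ and meet one another only at common terminals, that the same hold for the $A'_i$, and that the bijections between terminals fit together into one bijection extending the given one. A rule can be transported to any similar pair.

A rule is {\em linear at the terminal $p$} if exactly one child contains $p$, and this child is the image of $(A,A')$ under return maps at $p$ and $p'$ whose orders $m,m'$ satisfy
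\begin{equation}\label{eq:linear}
\frac{m'\chi(p')}{m\chi(p)}=\rho(p,p').
\end{equation}

A {\em finite system} is a finite list of pairs with rules, in which every child is identified by similarities with a member of the list. In a linear rule, the child at $p$ is to be identified with the pair itself. We require that if one starts from any member and any terminal $p$, and passes repeatedly to a child containing $p$, one always reaches a rule which is linear at $p$.

\begin{prop}\label{prop:rules}
If $(J_f,J_g)$ belongs to a finite system, then $J_f$ and $J_g$ are quasisymmetrically equivalent.
\end{prop}

\pf Applying the rules repeatedly produces a tree of pairs, each similar to a member of the list. By finiteness and bounded distortion, the following hold with uniform constants.
\begin{enumerate}
\item[(a)] On both sides, each child has diameter comparable to that of its parent.
\item[(b)] On both sides, the distance between the terminals of a segment is comparable to its diameter.
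\item[(c)] If a descendant $(A_1,A_1')$ of $(A,A')$ contains a terminal $p$ of $A$, then
\[ \frac{\diam A_1'}{\diam A'}\asymp\Big(\frac{\diam A_1}{\diam A}\Big)^{\rho(p,p')}. \]
\end{enumerate}
Indeed, (c) follows from \eqref{eq:linear}, since a linear rule is reached in a bounded number of steps.

A piece of diameter $r$ has a point at distance at least $r/8$ from its terminals. By bounded turning, its interior contains a ball of the Julia set of radius comparable to $r$. So a ball of radius $r$ meets boundedly many pieces of diameter comparable to $r$ with disjoint interiors. Since every rule has at least two children, (a) implies that diameters are halved after boundedly many generations, on both sides. Pieces of one generation intersect exactly when their partners do. Hence there is a homeomorphism $H:J_f\to J_g$ with $H(A)=A'$ for all pairs of the tree.

Let $\CC_r$ be the set of maximal pieces of the tree in $J_f$ with diameter at most $r$. They cover $J_f$, and their diameters are comparable to $r$. Let $s(x,r)$ be the largest diameter of $H(A)$ for $x\in A\in\CC_r$. This is nondecreasing in $r$, and $s(x,2r)\lesssim s(x,r)$.

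If two members of $\CC_r$ meet at $p$, they descend from two siblings which have $p$ as a terminal. By (a) and (c), their images have comparable diameters. We claim that
\begin{equation}\label{eq:cont}
\diam H(K)\asymp s(x,r)
\end{equation}
for each continuum $K\ni x$ of diameter $r$. The upper bound holds because $K$ is covered by a connected union of boundedly many members of $\CC_r$. For the lower bound, note that $K$ contains two terminals of some member of $\CC_{r/3}$. Otherwise, being connected, it would lie in a union of members with a common point, and so have diameter at most $2r/3$. Now apply (a) and (b).

Suppose that $|x-a|\le|x-b|$. Apply \eqref{eq:cont} to a continuum joining $x$ to $a$, and to the preimage of a continuum joining $H(x)$ to $H(b)$, both given by bounded turning. We obtain
\[ |H(x)-H(a)|\lesssim s(x,|x-b|)\lesssim|H(x)-H(b)|. \]
Thus $H$ is weakly quasisymmetric. For connected doubling spaces this implies that it is quasisymmetric \cite[Thm.\,10.19]{He}. \qed

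\section{Segments}

Fix a homeomorphism $h:J_f\to J_g$. A {\em transition} is the germ, at a point of $J_f\sqcup J_g$, of a composition of $h$, $h^{-1}$ and local branches of $f^{\pm1}$ and $g^{\pm1}$. It induces a bijection between the directions at this point and those at its image. Let $\VV$ be the set of points all of whose images under transitions are marked. It contains the nodes and is invariant under transitions.

A homeomorphism $\vp:A\to A'$ between pieces, in either Julia set, is {\em admissible} if it maps terminals onto terminals and $A\cap\VV$ onto $A'\cap\VV$, and if at each $x\in A\cap\VV$ some transition takes $x$ to $\vp(x)$ and acts like $\vp$ on the directions which enter $A$. Admissible maps are closed under composition, inversion and restriction. They include the similarities and the restrictions of $h$.

The {\em class} of an oriented segment is its class under admissible maps which preserve orientation. Let $\pat(A)$ be the set of classes of subsegments of $A$. For $x$ in the open spine put
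\[ \val^+(x)=\bigcap_{y>x}\pat(A[x,y]), \]
unless $x$ has an immediate successor, in which case $\val^+(x)=\emptyset$. Define $\val^-(x)$ in the same way on the left. These sets are the {\em values} of $A$. Admissible maps preserve them.

\begin{lemma}\label{lem:values}
Only finitely many sets occur as values. If $x$ has no immediate successor, then $\pat(A[x,y])=\val^+(x)$ for all $y>x$ close to $x$, and similarly on the left.
\end{lemma}

\pf If $x$ is marked, the second statement follows by iterating a return map, and the value is determined by one of finitely many periodic germs. If not, both values at $x$ equal $\pat(N)$, with $N$ as in Lemma \ref{lem:generic}. \qed

\gap

Let $\fa$ be a value of $A$ which is maximal for inclusion. Let $Z$ be the set of points $x$ of the open spine with $\val^+(x)=\fa$ or $\val^-(x)=\fa$. Call $x\in Z$ {\em regular} if there is a subsegment whose class is in $\fa$, and whose open spine contains $x$ and points of $Z$ on both sides of $x$. Otherwise call $x$ {\em singular}. Since $\fa$ is closed under taking subsegments, regularity can be tested in any subsegment whose open spine contains points of $Z$ on both sides of $x$.

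A {\em shuffle} is a subsegment with marked terminals, at both of which $Z$ accumulates from within, and whose open spine contains no singular point. A {\em gap} of a shuffle is the subsegment between two consecutive points of $Z$ in it. Its {\em blocks} are of two kinds:
\begin{itemize}
\item a gap, together with the branches hanging at its terminals;
\item a node of $Z$ in the open spine which bounds no gap, together with the branches hanging there.
\end{itemize}
Two blocks are {\em equivalent} if one is carried to the other by an orientation-preserving admissible map between subsegments which contain them in their interiors.

\begin{lemma}\label{lem:structure}
\begin{enumerate}
\item The set $Z$ is closed in the open spine. The singular points are marked and do not accumulate in the open spine.
\item Suppose that $A$ has marked terminals. A subsegment between two consecutive points of the set of singular points and terminals either has fewer values than $A$, or is a shuffle.
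\item The blocks of a shuffle are disjoint. Its gaps have marked terminals and fewer values than $A$. The part of a shuffle between two blocks, or between a block and a terminal, is a shuffle.
\item Every shuffle contains a block equivalent to any given block.
\end{enumerate}
\end{lemma}

\pf We begin with an observation.
\begin{quote}
$(*)$ If $\val^+(x)=\fa$, and $x$ is in the open spine of a subsegment $N$ whose class is in $\fa$, then $Z$ accumulates at $x$ from the right.
\end{quote}
Indeed, every $A[x,y]$ contains an admissible image of $N$, and hence an image of $x$ in its open spine. The same holds on the left.

(1) Suppose that $Z$ accumulates from the right at a point $w$ of the open spine. By Lemma \ref{lem:values}, $\val^+(w)=\pat(A[w,y])\supset\fa$ for $y$ near $w$. Equality holds by maximality. So $w\in Z$, and the subsegment $A[w,y]$ shows that the points of $Z$ just to the right of $w$ are regular. By Lemma \ref{lem:generic} and $(*)$, an unmarked point of $Z$ is regular and is a limit of $Z$ from both sides.

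(2) Let $d$ be the left terminal of the subsegment. If its open spine misses $Z$, then $\fa$ is not one of its values. Otherwise we must show that $Z$ accumulates at $d$; the other terminal is treated in the same way. If it does not, let $x$ be the first point of $Z$ after $d$, and let $N$ show that $x$ is regular. Then $d$ belongs to $Z$ and to the open spine of $N$. By $(*)$ we have $\val^+(d)\neq\fa$, so $\val^-(d)=\fa$ and $Z$ accumulates at $d$ from the left. Thus $d$ is regular, a contradiction.

(3) By $(*)$ a regular point is not isolated in $Z$, so gaps are disjoint, and $Z$ accumulates at each block from both sides. The terminals of a gap are marked by the proof of (1), and its open spine misses $Z$.

(4) By regularity, a block lies in the interior of a subsegment whose class is in $\fa$. Every shuffle contains points of $Z$ in its open spine, so it contains an admissible image of this subsegment. \qed

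\gap

We say that the direction of $A$ at a terminal $p$ is {\em rigid} if the singular points accumulate at $p$, for some orientation of $A$ and some maximal value. In the next lemma we write $p$ as the left terminal.

\begin{lemma}\label{lem:rigid}
Suppose that the direction of $A$ at $p$ is rigid.
\begin{enumerate}
\item No subsegment $A[p,y]$ has the same class as a subsegment $A[x,y']$ with $x$ in the open spine. Moreover, $p\in\VV$ and $A$ is not circular.
\item An admissible map defined on some $A[p,y]$ takes this direction to a rigid direction at a point $p'$. It has an exponent along it, which depends only on the two directions and is a rational multiple of $\chi(p')/\chi(p)$.
\end{enumerate}
\end{lemma}

\pf Admissible maps preserve singular points near $p$, so they preserve rigidity. In (1), the singular points would therefore accumulate at $x$, which Lemma \ref{lem:structure} forbids. Subsegments as in (1) do exist if $p$ is unmarked, by Lemma \ref{lem:generic}. They also exist if $A$ is circular, since the return map of a periodic circle is conjugate to $z\mapsto z^d$ with $d\ge2$. So $A$ is not circular and $p$ is marked. The same applies to all images of $p$ under transitions, whence $p\in\VV$.

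For (2), list the singular points near $p$ as a sequence $x_n\to p$. An admissible map sends them, up to a shift of the indices, to the corresponding sequence $x_n'\to p'$, which depends only on the image direction. Return maps shift these sequences. We may choose their orders $m,m'$ so that both shifts are by the same number $k$. The points of $A$ between $x_n$ and $x_{n+1}$, including the branches hanging at $x_n$, are at distance comparable to $e^{-nm\chi(p)/k}$ from $p$, and likewise on the other side. So the exponent is $m'\chi(p')/m\chi(p)$. \qed

\gap

For the rest of this section and in the next one, we assume:
\begin{quote}
(B) At each point of $J_f$, the map $h$ has the same exponent along all rigid directions.
\end{quote}
The branches of $f^{\pm1}$ and $g^{\pm1}$ have exponent $1$, so every transition also has one common exponent along the rigid directions at a point. Two transitions from $p$ to $p'$ have the same exponent. Indeed, some power of their quotient fixes a rigid direction, and so has exponent $1$ by Lemma \ref{lem:rigid}.

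For marked points $p\in J_f$ and $p'\in J_g$, let $\rho(p,p')$ be this exponent if $p$ has a rigid direction and some transition takes $p$ to $p'$. In all other cases put $\rho(p,p')=\chi(p')/\chi(p)$. This number depends only on the grand orbits. Since it is a rational multiple of $\chi(p')/\chi(p)$, equation \eqref{eq:linear} can always be solved.

\begin{prop}\label{prop:segments}
Let $\vp:A\to A'$ be an admissible map between segments of $J_f$ and $J_g$ with marked terminals. Then $(A,A')$ belongs to a finite list of pairs of segments with rules, which satisfies the conditions for a finite system except that some children are pairs of branches. The two branches of such a child are admissibly isomorphic, and are similar to hanging branches of $A$ and $A'$.
\end{prop}

\pf We argue by induction on the number of values, first for circular segments and then for all others. A segment with no values is a bead. This does not occur among the subsegments of a circular segment, and in the second induction we split a bead into its two circular segments.

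Fix a maximal value $\fa$ of $A$, which is also one of $A'$. Below, shuffles and blocks are those of $A$ and $A'$. Two equivalent blocks decompose into pairs of admissibly isomorphic hanging branches and at most one pair of gaps, to which the induction hypothesis applies. So pairs of equivalent blocks may be used freely in rules.

\gap

{\em Step 1: reduction to shuffles.} Suppose that the singular points $x_n$ accumulate at a terminal $p$. Take $k,m,m'$ as in the proof of Lemma \ref{lem:rigid}, and $n$ large. Consider the pair formed by $A[p,x_n]$ and its image under $\vp$, and cut it at $x_{n+1},\dots,x_{n+k}$ and their images. The child containing $p$ is the image of the pair under the return maps. Since $p\in\VV$, some transition acts like $\vp$ on the direction at $p$. So the exponent of $\vp$ is $\rho(p,p')$, and this rule is linear at $p$.

Cut off such a pair at each terminal where singular points accumulate, and cut the rest of $(A,A')$ at the finitely many remaining singular points. By Lemma \ref{lem:structure}, every other pair of segments arising here either has fewer values, or is a pair of shuffles. It remains to treat an arbitrary pair of shuffles $S\subset A$, $S'\subset A'$. We no longer assume that $S'=\vp(S)$.

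\gap

{\em Step 2: tiles and combs.} Call a shuffle {\em inner} if it lies between two blocks of a larger one. If a cell is a subsegment and its open spine meets $Z$, call the smallest subsegment containing this part of $Z$ a {\em tile}. Values are preserved by similarities, so there are finitely many similarity classes of tiles.

An inner shuffle can be cut at blocks into finitely many tiles. To see this, take $n$ so large that each of the two bounding blocks contains a point of $V_n$ on the spine, and use the tiles of level $n$ between them. The points of $V_n$ are nodes, and $Z$ has no isolated points here, so consecutive tiles are separated by exactly one block. Each block of the shuffle separates two tiles at some first level. With finitely many exceptions, it is then interior to a tile of the preceding level. Hence the blocks fall into finitely many equivalence classes. By Lemma \ref{lem:structure}(4), each class occurs in every shuffle.

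Given any shuffle $S$, fix a return map $\tau$ at its left terminal and a block $\Gamma$ in the domain of $\tau$. For each class $c$, choose a block $\Gamma_c$ of this class between $\tau(\Gamma)$ and $\Gamma$. Given a finite sequence of classes $c_1,\dots,c_n$, cut $S$ at the blocks
\[ \tau^{n}(\Gamma_{c_1}),\ \tau^{n-1}(\Gamma_{c_2}),\ \dots,\ \tau(\Gamma_{c_n}). \]
We call this {\em combing} $S$. The resulting shuffles lie in finitely many similarity classes, which depend on $S$ {\em but not on the sequence}. We make these choices once for each similarity class of tiles.

Call a pair {\em basic} if its first entry comes from combing a tile and its second entry is a tile. There are finitely many basic pairs up to similarity. Every pair $(S,S')$ of inner shuffles can be cut, at equivalent blocks, into finitely many basic pairs. Indeed, cut $S$ into tiles and comb $S'$ to match. In each resulting pair, cut the second entry into tiles and comb the first to match.

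\gap

{\em Step 3: the rules.} Let $(S,S')$ be the given pair of shuffles, or a basic pair. At each pair of terminals $p,p'$, choose return maps $\tau,\tau'$ satisfying \eqref{eq:linear}, and equivalent blocks $\Gamma,\Gamma'$ close to $p,p'$.

The shuffles from $p$ to $\Gamma$ and from $p'$ to $\Gamma'$ form an {\em end pair}. We cut it at $\tau(\Gamma)$ and $\tau'(\Gamma')$. This leaves its own image under the return maps, and a pair of inner shuffles, which we cut into basic pairs. This rule is linear at $p$.

The rule for $(S,S')$ cuts off the two end pairs, and cuts the inner shuffles between them into basic pairs. Only finitely many pairs have been used. At any terminal of any of them, a linear rule is reached within three steps, unless we pass to a pair already treated by induction. \qed

\section{Branches}

Proposition \ref{prop:segments} leaves us with pairs of branches. The difficulty is that a branch of bounded geometry may be mapped to one whose root is arbitrarily deep in comparison with its size. We show that the maps can be chosen so that only finitely many shapes occur.

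Call a branch {\em standard} if its root lies in $V$, or if for some $n\ge1$ its root lies in $V_n$ and the branch lies in a cell of level $n-1$. Let $n$ be the largest such integer, or $0$ if there is none. If $n\geq 1$, then $f^{n-1}$ maps the branch onto one rooted in $V_1$. So there are finitely many standard branches up to similarity.

By the maximality of $n$, a standard branch $B$ contains a point $z\in V_n$ other than its root. We choose $z$ for the finitely many branches with $n\le1$, and pull these choices back. The {\em trunk} of $B$ is the segment from the root to $z$, taken to be the bead if these points lie on a circle. The {\em offshoots} of $B$ are the hanging branches of the trunk, and the branches at $z$ which do not contain the root.

Offshoots are standard. This is clear for those rooted in $V_n$. One which is rooted in $V_k\setminus V_{k-1}$ with $k>n$ lies in a cell of level $k-1$, by Lemma \ref{lem:cells}(3). The {\em descendants} of $B$ are its offshoots, their offshoots, and so on. A standard branch with $n\geq1$ contains no point of $V_{n-1}$ except possibly its root. Hence each node lies in only finitely many descendants of $B$.

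\begin{prop}\label{prop:branches}
There is a set $\NN$ of pairs $(B,N)$, finite up to similarity, with the following properties.
\begin{enumerate}
\item In each pair, $B$ is a standard branch of $J_f$ and $N$ is a branch of $J_g$. All pairs of admissibly isomorphic standard branches belong to $\NN$.
\item For each $(B,N)\in\NN$ there is an admissible map $\vp:B\to N$ such that, for every offshoot $B_1$ of $B$, the pair $(B_1,\vp(B_1))$ is similar to a member of $\NN$. All but finitely many of the branches $\vp(B_1)$ are standard.
\end{enumerate}
\end{prop}

We need a result on words. A {\em word} is a countable linearly ordered set whose elements are labelled by a finite alphabet. It is {\em regular} if it is the word formed by the leaves of a labelled, ordered, finitely branching rooted tree which has finitely many subtrees up to isomorphism. Thomas \cite{Th} proved that a regular word is determined, up to isomorphism among words, by a sentence of monadic second-order logic. For each $k$, there are finitely many monadic theories of words of quantifier depth $k$, and the theory of a concatenation depends only on those of the factors \cite{Sh}. Together these give:

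\begin{lemma}\label{lem:thomas}
Given finitely many regular words, there is an equivalence relation $\equiv$ on words which has finitely many classes and is compatible with concatenation, such that any word equivalent to one of the given words is isomorphic to it.
\end{lemma}

\noindent{\bf Proof of Proposition \ref{prop:branches}.}
A {\em path} in a branch is the segment from its root to another of its nodes, with the same convention as for trunks. Its {\em sites} are its beads, and the points of $\VV$ on its spine other than the root. A point site is taken together with its incoming and outgoing directions along the path, and with all the other branches at that point. Thus every branch off the path belongs to exactly one site.

An {\em isomorphism} of beads is an admissible map preserving the order of the terminals. An isomorphism of point sites consists of a transition respecting the incoming and outgoing directions, and of admissible maps between the other branches which it matches. Two sites in $J_f$ have the same {\em type} if there is an isomorphism between them made of branches of $f^{\pm 1}$ which is a similarity on the bead, or on each of the other branches.

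The sites of the trunk of a standard branch $B\subset J_f$, labelled by their types, form a word $w(B)$. These words are regular, over a finite alphabet, and there are finitely many of them. Indeed, cut the spines of the cells of level $n$ at the points of $f^{-n}(E)$. By Lemma \ref{lem:cells}(3), each resulting segment of level $0$ is a finite concatenation of sites and of segments similar to those of level $0$. Every site appears after finitely many such substitutions, and every trunk is a finite concatenation of sites and such segments. Let $\equiv$ be given by Lemma \ref{lem:thomas} for the words $w(B)$.

A path in $J_g$ is {\em labelled} if each of its sites is given an isomorphism from a site of a trunk in $J_f$. It then has a word over the same alphabet. We use the following gluing principle. Suppose that $B$ and $N$ are admissibly isomorphic, and that some labelled path in $N$ has a word isomorphic to $w(B)$. Then the isomorphisms of the sites combine to give an admissible map $B\to N$ which takes the trunk to this path. Indeed, the points of a spine outside $\VV$ correspond to the cuts of the word with no adjacent letter, so the isomorphism of words extends to a homeomorphism of the spines. The diameters of the sites tend to $0$ on both sides, so the resulting bijection is continuous. It is admissible at the root by hypothesis, and elsewhere by construction.

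\gap

An {\em occurrence} consists of an admissible map $\Phi$ from a standard branch $B\subset J_f$ onto a branch of $J_g$, and of a standard branch $B'\subset\Phi(B)$, such that the image of the trunk of $B$ ends at a point $z'\in B'$ other than the root. The part of this image in $B'$ is a path, labelled by $\Phi$. The {\em state} of the occurrence consists of the similarity class of $B'$ and the $\equiv$-class of the word of this path. Its {\em depth} is the number of descendants of $B'$ which contain $z'$ other than as their root.

There are finitely many states. For each of them choose an occurrence $(\Phi,B,B')$ of least depth, and let $t'$ be the end of the trunk of $B'$. Call $(B_1,\Phi(B_1))$ an {\em extra pair} if $B_1$ is a descendant of $B$ whose image lies in $B'$ and contains $t'$ other than as its root. There are finitely many extra pairs. Let $\NN$ consist of these and of all pairs of admissibly isomorphic standard branches.

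Call a labelled path {\em good} if each branch off the path forms, with the branch of $J_f$ assigned to it by the labelling, a pair similar to a member of $\NN$, and if all but finitely many branches off the path are standard.

Consider a chosen occurrence. Let $\gamma$ be the image under $\Phi$ of the trunk of $B$, restricted to $B'$, or of the trunk of the first entry of one of its extra pairs. Then $\gamma$ starts on the spine of the trunk of $B'$. It either ends on this spine or on one of its beads, or else it turns into an offshoot $B_1'$ of $B'$. Up to that point, each branch off $\gamma$ is either an offshoot of $B'$, and so is standard, or is the one branch containing $t'$ other than as its root, and so belongs to an extra pair. Thus this initial part of $\gamma$ satisfies the conditions for being good. The rest of $\gamma$, if any, defines an occurrence in $B_1'$.

We claim that every state is realized by a good path in a branch of the given similarity class. We argue by induction on the least depth. Take $\gamma$ to be the path of the chosen occurrence. If the depth is $0$, it is good. Otherwise it turns into $B_1'$, where it defines an occurrence of smaller depth. By induction, we can replace its part in $B'_1$ by a good path with an equivalent word. The new path is good, and its word is equivalent to the old one because $\equiv$ is compatible with concatenation. This proves the claim.

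Now let $(B,N)\in\NN$. If $N$ is standard, an admissible map $B\to N$ defines an occurrence with $B'=N$, and the claim gives a good path in $N$ whose word is equivalent to $w(B)$. If $(B,N)$ is an extra pair, we obtain such a path from the corresponding $\gamma$, by replacing its part in $B_1'$ as above. By Lemma \ref{lem:thomas}, the word of the good path is isomorphic to $w(B)$. The gluing principle provides $\vp$. \qed

\section{Proofs of Theorems \ref{thm:uni} and \ref{thm:main}}

\begin{prop}\label{prop:B}
If some homeomorphism $h:J_f\to J_g$ satisfies {\rm (B)}, then $J_f$ and $J_g$ are quasisymmetrically equivalent.
\end{prop}

\pf Choose $x_0$ in the set $V$ of $f$. Since $h(x_0)$ is a node, we may assume that it lies in the set $V$ of $g$. The branches at $x_0$ and at $h(x_0)$ are standard and are matched by $h$. This gives a rule for $(J_f,J_g)$ whose children lie in $\NN$.

For $(B,N)\in\NN$, take $\vp$ from Proposition \ref{prop:branches}. Remove the offshoots at the end of the trunk, and cut the trunk at the roots of the finitely many offshoots whose images are not standard. If such a root lies on a bead, first cut at the terminals of the bead and split it into its circular segments. Transporting this decomposition by $\vp$ gives a rule for $(B,N)$.

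Its children are pairs of branches similar to members of $\NN$, and pairs of admissibly isomorphic segments all of whose hanging branches are standard. Apply Proposition \ref{prop:segments} to the latter. The pairs of branches which it leaves are again similar to members of $\NN$. The root of $B$ belongs only to children which are segments, so a linear rule is always reached there too. We have obtained a finite system, and Proposition \ref{prop:rules} applies. \qed

\gap

\noindent{\bf Proof of Theorem \ref{thm:main}.}
Two branches at $p$ contain points at any given small distance from $p$. A quasisymmetry sends such points to points at comparable distances from the image of $p$. So it is balanced at $p$.

Conversely, suppose that $h$ is balanced at the marked points of $J_f$. These are the iterated preimages of finitely many cycles, which depend only on $f$. By Lemma \ref{lem:rigid}, rigid directions occur only at marked points, and $h$ has an exponent along each of them. So (B) holds, and Proposition \ref{prop:B} applies. \qed

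\gap

\noindent{\bf Proof of Theorem \ref{thm:uni}.}
If the Julia sets are disconnected, they are uniformly perfect, uniformly disconnected Cantor sets, and the conclusion follows from \cite[Prop.\,15.11]{DS}. So assume that they are connected, and that $f$ and $g$ are critically finite. We show that every homeomorphism $h$ satisfies (B).

We claim that if a point $p$ has two rigid directions, then the transitions made of branches of $f^{\pm1}$ permute the directions at $p$ transitively. We may assume that $p$ is periodic, of period $k$. For a unicritical polynomial, either $f^k$ permutes the external rays landing at $p$ transitively, or there are exactly two rays and both are fixed \cite{Mi,EMS}. In the first case the claim holds. We rule out the second.

Let $\delta_\pm$ be the two directions, and $O=\{p_n=f^n(p)\}$ the cycle. Let $I_\pm$ be short regulated arcs of the filled Julia set $K$ issuing from $p$ in these directions, with $p$ removed. No point $x\in I_+$ is eventually mapped to $p$. Otherwise one of the two directions at $x$ would be mapped to $\delta_+$. If this direction points away from $p$, we contradict Lemma \ref{lem:rigid}(1). If it points toward $p$, then an initial part of $I_+$ has a reversed copy at $x$. By the return map, this initial part itself contains a reversed copy, and reversing twice gives the same contradiction. The same holds for $I_-$.

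Hence $f^n(I_\pm)$ lies in a single component $W_\pm^n$ of $K\setminus O$. It is the component adjacent to $p_n$ in the direction $f^n(\delta_\pm)$, so it depends only on $n$ modulo $k$. Each of $I_\pm$ contains the center of a bounded Fatou component, and this center is eventually mapped to the unique critical point. Following the critical orbit, we find $m$ such that $W_+^n=W_-^{n+m}$ for all $n$.

Let $B_n$ be the component of $K\setminus\{p_n\}$ containing $W_+^n$. Since $W^n_+\ne W^n_-$, we have $p_{n+m}\ne p_n$. Then $p_{n+m}\in B_n$, while $p_n\notin B_{n+m}$. So $B_{n+m}\subsetneq B_n$ for all $n$, which is incompatible with periodicity. The claim follows, and it holds equally for $g$.

Now let $\delta_1\ne\delta_2$ be rigid directions at $p$. Their images are rigid directions at $h(p)$. By the claim, there are transitions $\tau$ and $\tau'$, made of branches of $f^{\pm1}$ and $g^{\pm1}$ respectively, with $\tau(\delta_1)=\delta_2$ and $\tau'(h(\delta_1))=h(\delta_2)$. Both $h$ and $\tau'h\tau^{-1}$ take $\delta_2$ to $h(\delta_2)$. By Lemma \ref{lem:rigid}(2) they have the same exponent along $\delta_2$. The exponent of the second is that of $h$ along $\delta_1$. This proves (B). \qed

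\section{Proof of Theorem \ref{thm:cubic}}

For each $k\ge3$ we construct a cubic polynomial $f_k$ whose Julia set is made of basilicas joined tip to tip. The two basilicas at a joint approach it at speeds in the ratio $(k-2):1$.

Let $Q(z)=z^2-1$, with fixed points $\alpha<0<\beta$. The cut points of $J_Q$ are the iterated preimages of $\alpha$, and each is a point of contact of two circles. A {\em chain} is a regulated arc which runs through a finite or infinite succession of Fatou components, each touching the next.

For $0\le j<k$, let $p_j$ be the landing point of the external ray of angle $2^j/(2^k-1)$. The part of $J_Q$ beyond $-\alpha$ lies between the rays of angles $\pm1/6$. It contains exactly $k-2$ of these points, namely $p_0,\dots,p_{k-3}$. In particular, the $p_j$ form a cycle which lies on no circle, and the regulated arc from $0$ to $p_j$ is an infinite chain.

For a cut point $x$, let $n(x)$ be the number of Fatou components crossed by the regulated arc from $\alpha$ to $x$. Then $n(Q(x))=n(x)-1$ if $x$ is equal to or beyond $-\alpha$, and $n(Q(x))=n(x)$ otherwise. Therefore $Q^k$ shifts the chain converging to $p_j$ by $k-2$ places. On the other hand, $Q$ shifts the chain $[0,\beta)$ by one place.

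Let $T$ be the regulated hull of $0$, $-1$ and the $p_j$. Take copies $L_0,\dots,L_{k-1}$ of the real segment $[-1,\beta]$, with vertices $-1,0,\beta$, and attach the end $\beta$ of $L_j$ to $p_j$. Define a self-map of the resulting tree to be $Q$ on $T$, the identity from $L_j$ to $L_{j+1}$ for $j<k-1$, and $Q$ from $L_{k-1}$ to $L_0$. Use the internal angles of the basilica at the Fatou vertices, and the angle $1/2$ at each $p_j$.

This is an abstract Hubbard tree with two simple critical points, both periodic. Poirier \cite{Po} proved that such a tree is realized by a critically finite polynomial provided that it is {\em expanding}: adjacent Julia vertices must have iterated images which are not adjacent. Here the only Julia vertices are the $p_j$, and no two are adjacent. We obtain a hyperbolic cubic polynomial $f_k$ with connected Julia set $J_k$.

The arrangement of the Fatou centers along the Hubbard tree of $f_k$ is determined by the dynamics on the vertices, so it is the same as in the model. Consecutive centers belong to touching components, since no regulated arc lies in $J_k$. Also, every branch at a periodic cut point meets the tree, since otherwise it could be pulled back univalently onto itself. Call the iterated preimages of the $p_j$ {\em joints}. Pulling back these facts, we find:
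\begin{enumerate}
\item Every node is a point of contact of two circles, and has two branches. Every joint has two branches.
\item The regulated arc between any two circles is a finite union of chains. Consecutive chains meet at a joint, to which both converge.
\item From every circle there are chains leading to joints, which leave the circle at different points.
\item Let $\lambda_k$ be the modulus of the multiplier of the cycle $\{p_j\}$. The $n$th contact points of the two chains converging to a joint are at distances from it comparable to $\lambda_k^{-n/(k-2)}$ and $\lambda_k^{-n}$.
\end{enumerate}
For (3), lift a chain of the Hubbard tree by an iterate which has degree at least $2$ on the given circle.

\gap

We show that the sets $J_k$ are homeomorphic. Enumerate the circles of $J_k$. Consider branches of two kinds, according to whether the root is a contact point or a joint. In such a branch choose a chain from the root to a joint, as follows. Head for the first circle of the enumeration contained in the branch. Stop at the first joint if there is one on the way. Otherwise pass through this circle, and continue to a joint by (3).

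The circles of this chain are indexed by the positive integers for a branch of the first kind, and by all the integers for one of the second kind. Each of them carries a countable dense set of contact points. At each contact point off the chain there hangs one branch of the first kind, and at the final joint there hangs one of the second kind.

So for two branches of the same kind, in $J_k$ and in $J_l$, there is a homeomorphism between the closures of the unions of the circles of their chains, which matches the roots of hanging branches of the same kind. Start with the two branches at a joint, and repeat this in every pair of hanging branches.

By (2) and the choice of the chains, every circle is reached after finitely many steps. A nested sequence of the branches used therefore shrinks to a point. Indeed, a nondegenerate intersection would contain an arc of a circle, and then all these branches would contain the whole circle. Each generation has only finitely many branches above any given diameter, so the convergence is uniform by K\"onig's lemma. This holds on both sides, and the partial homeomorphisms converge to a homeomorphism $J_k\to J_l$.

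\gap

Finally, let $h:J_k\to J_l$ be any homeomorphism. Joints are the only cut points at which chains converge from both sides, so $h$ takes a joint to a joint. It takes the two sequences of contact points to the two sequences at the image, up to shifts of the indices. By (4), the exponents of $h$ along the two branches are $\log\lambda_l/\log\lambda_k$ times
\[ \frac{k-2}{l-2}\ \text{ and }\ 1,\qquad\text{or else}\qquad k-2\ \text{ and }\ \frac1{l-2}. \]
In either case they are equal only if $k=l$. So for $k\ne l$ no homeomorphism is balanced, and $J_k$ and $J_l$ are not quasisymmetrically equivalent. \qed

\end{document}
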